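\documentclass[letterpaper,twoside,10pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\swapnumbers
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem*{Thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Rems}[Thm]{Remarks}
\newtheorem{Not}[Thm]{Notation}
\newtheorem{Defs}[Thm]{Definitions}
\newtheorem{Hyps}[Thm]{Hypotheses}
\numberwithin{equation}{Thm}
\newcommand{\abs}[1]{\left\lvert#1\right\rvert}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\gen}[1]{\langle#1\rangle}
\newcommand{\bb}{b_1^{(2)}}
\newcommand{\Ex}{\mathbb{E}}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\lead}{lead}

\begin{document}

\title{$L^2$-Betti numbers, shortest relators\\ and free subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}
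\maketitle

\begin{abstract}
We prove that a torsion-free $d$-generator group is free as soon as its first
$L^2$-Betti number exceeds $d-2+\frac{\sqrt5-1}{2}$. We deduce, without assuming
any form of the Atiyah conjecture, that a torsion-free group has a non-abelian free
subgroup if its first $L^2$-Betti number exceeds $\frac{\sqrt5-1}{2}$, and that
positivity of this number suffices if the group is not virtually simple.
\end{abstract}

\section{Notation and background}\label{Sback}

All groups will be countable and discrete, and all vector spaces will be complex.
We write $F_2$ for the free group of rank two.

Let $G$ be a group and $E$ a finite-dimensional Hilbert space. The group $G$ acts by
left translation on the space $l^2(G,E)$ of square-summable functions $G\to E$.
For $v\in E$, let $\tilde v$ be the function which takes the value $v$ at $1$ and
vanishes elsewhere. A bounded $G$-operator $A$ on $l^2(G,E)$ has the trace
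$\tr_GA:=\sum_v\gen{A\tilde v,\tilde v}$, where $v$ runs over an orthonormal basis
of~$E$. The {\it von Neumann dimension} of a closed $G$-invariant subspace $K$ is
the trace of the orthogonal projection onto $K$, that is,
\begin{equation}\label{Edim}
\dim_GK=\sum_v\max\{\abs{\gen{\xi(1),v}}^2 : \xi\in K,\ \norm{\xi}\le1\}.
\end{equation}
It does not depend on the inner product of $E$, and the rank-nullity formula holds
for bounded $G$-maps, with images replaced by their closures;
see~\cite[\S1.1]{Lueck02}. If $A$ is positive and nonzero, then the Cauchy-Schwarz
inequality, applied to $A$ and its support projection, gives
\begin{equation}\label{Emoment}
\dim_G\ker A\le\dim E-\frac{(\tr_GA)^2}{\tr_G(A^2)}.
\end{equation}

\begin{Defs}\label{Dcayley}
A {\it generating family} of $G$ is a finite set $X$ together with a map $X\to G$
whose image generates $G$. A {\it relator} is a nonempty reduced word in $X^{\pm1}$
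which represents $1$ in $G$. The {\it girth} of $(G,X)$ is the least length of a
relator; it is $\infty$ precisely when $G$ is free on $X$.

The Cayley graph $\Gamma(G,X)$ has vertex set $G$ and edge set $G\times X$, and
$(g,x)$ runs from $g$ to $gx$. A function $z\colon G\times X\to\mathbb C$ is a
{\it circulation} if $\sum_xz(gx^{-1},x)=\sum_xz(g,x)$ for all $g\in G$. A finite
path determines a function on the edges, which counts traversals with sign, and
closed paths determine circulations. Let $\mathcal Z(G,X)$ be the closed linear span
of the closed paths in $l^2(G\times X)$, and let $\mathcal H(G,X)$ be its orthogonal
complement in the space of square-summable circulations. Put
$$\delta(G,X):=\dim_G\mathcal Z(G,X).$$
The first $L^2$-Betti number $\bb(G)$ equals $\dim_G\mathcal H(G,X)$, and hence
\begin{equation}\label{Ebetti}
\bb(G)-\tfrac1{\abs G}=\abs X-1-\delta(G,X),
\end{equation}
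where $\frac1\infty=0$; see, for example,~\cite{FK23}.\hfill\qed
\end{Defs}

\begin{Rems}\label{Rfacts}
The number $\bb(G)\in[0,\infty]$ is defined for every group $G$, and we shall use
the following properties.
\begin{enumerate}[\normalfont(i)]
\item\label{Iindex} If $H$ has finite index in $G$, then $\bb(H)=[G:H]\,\bb(G)$;
see~\cite[Theorem~6.54(6)]{Lueck02}.
\item\label{Ifinite} If $N$ is a finite normal subgroup of $G$, then
$\bb(G/N)=\abs N\bb(G)$; this is a special case
of~\cite[Th\'eor\`eme~6.3]{Gaboriau02}.
\item\label{Iamen} (Cheeger-Gromov) If $G$ is finite, or has an infinite amenable
normal subgroup, then $\bb(G)=0$; see~\cite[Theorem~7.2]{Lueck02}.
\item\label{Iunion} If $G$ is an ascending union of subgroups $G_i$, then
$\bb(G)\le\sup_i\bb(G_i)$. This holds because homology commutes with direct limits
and dimension is cofinal; see~\cite[Theorem~6.7]{Lueck02}.
\item\label{Inormal} (Gaboriau) If $G$ has an infinite normal subgroup $N$ of
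infinite index with $\bb(N)<\infty$, then $\bb(G)=0$;
see~\cite[Th\'eor\`eme~6.8]{Gaboriau02}.\hfill\qed
\end{enumerate}
\end{Rems}

\section{Summary of results}\label{Ssummary}

Dicks and Linnell~\cite[Theorem~4.2]{DL07} showed that, if $G=\gen{X\mid q^m}$ is a
one-relator group and $q$ is not a proper power, then $\delta(G,X)=\frac1m$. They
also showed that a left-orderable two-generator group with $\bb\ne0$ is
free~\cite[Corollary~6.10]{DL07}. In the torsion-free case, both results rest on the
following consequence of the Atiyah conjecture, which Linnell~\cite{Linnell92} had
proved for left-orderable groups.
\begin{equation}\tag{$\star$}
\text{Each nonzero element of $\mathbb ZG$ acts injectively on $l^2(G)$.}
\end{equation}
Peterson and Thom~\cite[Theorem~4.1 and Corollary~4.4]{PT11} went on to prove that
a torsion-free group which satisfies $(\star)$ and has $\bb>0$ contains $F_2$, and
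they raised the problem of removing $(\star)$. Some restriction on torsion is
needed, for Osin~\cite[Theorem~2.3]{Osin09} constructed $d$-generator torsion groups
with $\bb$ arbitrarily close to $d-1$. Free subgroups were obtained without
$(\star)$ by Lackenby~\cite{Lackenby10} for finitely presented groups which are
residually finite $p$-groups, and by Osin~\cite{Osin15} for finitely presented
virtually indicable groups. We note that $(\star)$ implies that $\mathbb ZG$ has no
zerodivisors, and that the analogous assertion about $\mathbb F_2G$ fails for some
torsion-free groups~\cite{OpenAI26}.

Our aim is to find out what is true for all groups.

In Section~\ref{Skernel}, we bound the $L^2$-kernel of a linear system over an
arbitrary group in terms of the size of the system and the girth. The coefficients
of the system do not enter into the bound.

In Section~\ref{Sshort}, we apply this to a shortest relator. For a positive integer
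$m$, let
$$\omega(m):=\tfrac1m+\tfrac12-\sqrt{\tfrac14+\tfrac1{m^2}}.$$
This is a positive decreasing function of $m$, with $\omega(1)=\frac{3-\sqrt5}2$ and
$\omega(m)>\frac1m-\frac1{m^2}$. Theorem~\ref{Tshort} says that, if a shortest
relator of $(G,X)$ is $q^m$, where $q$ is not a proper power, then
$$\bb(G)-\tfrac1{\abs G}\le\abs X-1-\omega(m).$$
Thus the Dicks-Linnell formula is an upper bound for every finitely generated group,
up to an error of less than $\frac1{m^2}$, whatever the other relators may be. In
particular, {\it a torsion-free $d$-generator group with
$\bb>d-2+\frac{\sqrt5-1}2$ is free of rank $d$}. The closest earlier result that we
know of is Thom's inequality $\delta(G,X)\ge\frac1\gamma$, where $\gamma$ is the
girth~\cite{Thom15}; Feldkamp and Kionke~\cite{FK23} obtained further bounds from
explicit cycles. Our bound is independent of the length of the relator, and this is
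what allows it to detect free groups.

In Section~\ref{Srandom}, we show that, in a finitely generated torsion-free group
with $\bb>0$, the subgroup generated by $d$ long random words is, with probability
tending to one, either free of rank $d$ or of finite index.

In Section~\ref{Sfree}, we arrive at the main result.

\begin{Thm*}
Let $G$ be a torsion-free group. Then $G$ contains $F_2$ if either
\begin{enumerate}[\normalfont(a)]
\item $\bb(G)>\frac{\sqrt5-1}2$, or
\item $\bb(G)>0$ and $G$ has no simple subgroup of finite index.
\end{enumerate}
Moreover, an arbitrary group with $\bb\ge1$ either contains $F_2$ or has elements of
arbitrarily large finite order.
\end{Thm*}

Case (a) includes all the nonzero values of $\bb$ that the Atiyah conjecture
permits. We have not removed $(\star)$ completely: the theorem says nothing about
virtually simple groups with $0<\bb\le\frac{\sqrt5-1}2$.

Section~\ref{Sorder} is a short complement, independent of the rest. Dicks and
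Linnell~\cite[Corollary~6.12]{DL07} proved that the two-generator subgroups of a
left-orderable group of homological dimension one are free. We observe that an
argument of Kropholler, Linnell and L\"uck~\cite{KLL09} extends this to all finitely
generated subgroups.

\section{Preliminary results about kernels}\label{Skernel}

In this section, $X$ is a generating family of a group $G$, and $\gamma$ is the
girth of $(G,X)$.

\begin{Not}\label{Nsheaf}
Let $W$ be a finite-dimensional vector space. For each $x\in X$, let $E_x$ be a
finite-dimensional vector space with two linear maps
$\iota_x,\tau_x\colon E_x\to W$. In Friedman's terminology~\cite{Friedman15}, this
is a sheaf on the graph with one vertex and edge set~$X$.

Put $E=\bigoplus_xE_x$ and $e=\dim E$. For $\xi\in l^2(G,E)$, we write $\xi(g,x)$
for the $E_x$-component of $\xi(g)$. Define
$\partial\colon l^2(G,E)\to l^2(G,W)$ by
$$(\partial\xi)(g)=\sum_{x\in X}\bigl(\tau_x\xi(gx^{-1},x)-\iota_x\xi(g,x)\bigr).$$

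A subspace $V$ of $E$ is {\it graded} if $V=\bigoplus_xV_x$ with
$V_x\subseteq E_x$, and we then put $W_V=\sum_x(\iota_xV_x+\tau_xV_x)$. An inner
product on $V$ is {\it graded} if it makes the $V_x$ pairwise orthogonal, and an
operator on $V$ is {\it graded} if it preserves each $V_x$.\hfill\qed
\end{Not}

\begin{Thm}\label{Tkernel}
With Notation~$\ref{Nsheaf}$, let $\mu\ge0$, and suppose that
$\dim W_V\ge\dim V+\mu$ for every nonzero graded subspace $V$ of $E$. Then
$\theta:=\dim_G\ker\partial$ satisfies
$$\theta(\theta+\mu)\le(e/\gamma)^2.$$
\end{Thm}

The plan is to pair an element of the kernel with an element of the cokernel, edge
by edge. The result is a summable circulation, and our first lemma says that it is
small on every edge. Our second lemma supplies an inner product for which it is
large on some edge. Kernels and cokernels are paired in a related way by Mai,
Speicher and Yin~\cite{MSY23}. The idea of choosing a balanced inner product comes
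from Forster~\cite{Forster02} and Gurvits~\cite{Gurvits04}.

\begin{Lem}\label{Lflow}
If $z$ is a summable circulation on $\Gamma(G,X)$, then
$\abs{z(f)}\le\norm z_1/\gamma$ for every edge $f$.
\end{Lem}

\begin{proof}
We may assume that $z(f)\ne0$ and $\gamma\ge2$. On multiplying $z$ by a scalar of
modulus one and taking the real part, we may assume that $z$ is real. Discard the
edges where $z$ vanishes, and orient the others so that $z$ is positive. Suppose
that $f$ now runs from $u$ to $v$.

For $0\le i\le\gamma-2$, let $S_i$ be the finite set of vertices that can be reached
from $v$ by a directed path of length at most $i$. Then $u\notin S_i$, since there is
no circuit of length less than $\gamma$. Thus $f$ enters $S_i$, and the sum of $z$
over the edges leaving $S_i$ is at least $z(f)$. These edges end in $S_{i+1}-S_i$.
Hence we have $\gamma-1$ disjoint sets of edges, none containing $f$, and
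$\norm z_1\ge\gamma z(f)$.
\end{proof}

\begin{Lem}\label{Lscale}
Let $K$ be a closed $G$-invariant subspace of $l^2(G,E)$ with $\dim_GK=\theta>0$.
There exist a nonzero graded subspace $V$ of $E$, a graded inner product on $V$, and
a number $\lambda\ge\theta/e$, such that the following holds with respect to this
inner product. For each $x\in X$ and each unit vector $v\in V_x$, there is some
$\xi\in K\cap l^2(G,V)$ with $\norm\xi\le1$ and $\gen{\xi(1,x),v}=\sqrt\lambda$.
\end{Lem}

\begin{proof}
We begin with an arbitrary graded inner product on $E$. Let $R$ be a positive
definite graded operator on $E$, acting pointwise on $l^2(G,E)$, and let $P_R$ be
the orthogonal projection onto $R^{-1/2}K$. Let $C(R)$ be the graded operator such
that $\gen{C(R)v,v}=\norm{P_R\tilde v}^2$ for all $x\in X$ and $v\in E_x$. Then
$0\le C(R)\le1$ and $\tr C(R)=\theta$. Put $\Phi(R)=R^{1/2}C(R)R^{1/2}$. We have
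\begin{equation}\label{EPhi}
0\le\Phi(R)\le R,\qquad\tr(R^{-1}\Phi(R))=\theta,
\end{equation}
and, for $v\in E_x$,
\begin{equation}\label{Emax}
\gen{\Phi(R)v,v}=\max\{\abs{\gen{\xi(1),v}}^2:\xi\in K,\ \lVert R^{-1/2}\xi\rVert\le1\}.
\end{equation}
By~\eqref{Emax}, $t^{-1}R\le R'\le tR$ implies
$t^{-1}\Phi(R)\le\Phi(R')\le t\Phi(R)$. Hence $\Phi$ is continuous.

Let $\epsilon>0$. The graded Hermitian operators $R$ with $\tr R=1$ and
$R\ge\frac\epsilon{1+\epsilon e}I$ form a nonempty compact convex set.
By~\eqref{EPhi}, this set is mapped into itself by
$R\mapsto(\Phi(R)+\epsilon I)/\tr(\Phi(R)+\epsilon I)$. Brouwer's theorem gives a
fixed point $R_\epsilon$, so that
$$\Phi(R_\epsilon)+\epsilon I=\lambda_\epsilon R_\epsilon
\quad\text{for some }\lambda_\epsilon\le1+\epsilon e.$$
Multiplying by $R_\epsilon^{-1}$ and taking traces, we find that
$\lambda_\epsilon e\ge\theta$. Along some sequence $\epsilon\to0$, we have
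$R_\epsilon\to R$ and $\lambda_\epsilon\to\lambda$, where $R\ge0$ has trace $1$ and
$\lambda\ge\theta/e$.

Let $V=\im R$, with the new inner product $\gen{u,Rv_0}_V:=\gen{u,v_0}$ for $u\in V$
and $v_0\in E$. A unit vector of $V_x$ has the form $v=Rv_0$, where $v_0\in E_x$ and
$\gen{Rv_0,v_0}=1$. By~\eqref{Emax}, there is some $w_\epsilon$ in the unit ball of
$l^2(G,E)$ such that $R_\epsilon^{1/2}w_\epsilon\in K$ and
$$\gen{R_\epsilon^{1/2}w_\epsilon(1),v_0}
=\bigl(\lambda_\epsilon\gen{R_\epsilon v_0,v_0}-\epsilon\norm{v_0}^2\bigr)^{1/2}.$$
Let $w$ be a weak limit of a subsequence of the $w_\epsilon$, and put
$\xi=R^{1/2}w$. Since $K$ is weakly closed, $\xi\in K\cap l^2(G,V)$. Also
$\norm\xi_V\le\norm w\le1$, and
$\gen{\xi(1,x),v}_V=\gen{\xi(1),v_0}=\sqrt\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{Tkernel}$]
We may assume that $\theta>0$. Apply Lemma~\ref{Lscale} to $K=\ker\partial$, and put
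$e'=\dim V$. We use the inner product on $V$ given by the lemma, and any inner
product on $W_V$, and we regard $\iota_x$ and $\tau_x$ as maps $V_x\to W_V$. Let
$\partial_V\colon l^2(G,V)\to l^2(G,W_V)$ be the restriction of $\partial$.
By~\eqref{Edim}, $\dim_G\ker\partial_V\ge\lambda e'$. Hence
$K':=(\im\partial_V)^\perp$ satisfies
$$\dim_GK'=\dim W_V-e'+\dim_G\ker\partial_V\ge\mu+\lambda e'.$$

For $y\in K'$, we have $\iota_x^*y(g)=\tau_x^*y(gx)$ for each edge $(g,x)$; denote
this element of $V_x$ by $\eta(g,x)$. Since the subspaces $\iota_xV_x$ and
$\tau_xV_x$ span $W_V$, the $G$-map $y\mapsto\eta$ is bounded below. Its image is
therefore a closed subspace of $l^2(G,V)$ of the same dimension as $K'$.
By~\eqref{Edim}, we can choose $y\in K'$ and $x_0\in X$ such that
$$\norm\eta\le1\quad\text{and}\quad\norm{\eta(1,x_0)}^2\ge\lambda+\mu/e'.$$
Let $\xi$ be the element given by Lemma~\ref{Lscale} for the unit vector in the
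direction of $\eta(1,x_0)$, and define
$$z(g,x):=\gen{\xi(g,x),\eta(g,x)}.$$
Then $\norm z_1\le\norm\xi\norm\eta\le1$, and $z$ is a circulation, because
$$\sum_x\bigl(z(gx^{-1},x)-z(g,x)\bigr)=\gen{(\partial\xi)(g),y(g)}=0.$$
Lemma~\ref{Lflow} now yields
$$\frac1{\gamma^2}\ge\abs{z(1,x_0)}^2\ge\lambda\Bigl(\lambda+\frac\mu{e'}\Bigr)
\ge\frac{\theta(\theta+\mu)}{e^2}.\qedhere$$
\end{proof}

\begin{Rem}
Equality can occur. If $G$ is cyclic of order $\gamma$, $X=\{x\}$, $E=W=\mathbb C$
and $\iota_x=\tau_x=1$, then $\mu=0$ and $\theta=\frac1\gamma$.\hfill\qed
\end{Rem}

\section{Shortest relators}\label{Sshort}

We next attach a linear system to a word.

\begin{Not}\label{Ncircle}
Let $q$ be a cyclically reduced word of length $L\ge1$ in $X^{\pm1}$ which is not a
proper power. Let $\Delta$ be the circle with $L$ vertices whose edges are oriented
and labelled by $X$ so that it spells $q$.

Let $W$ be the vector space with basis the vertices of $\Delta$, and let $\hat E_x$
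be the vector space with basis the edges labelled $x$. Let
$\iota_x,\tau_x\colon\hat E_x\to W$ send each edge to its initial and its terminal
vertex, respectively. Let $E_x$ consist of the elements of $\hat E_x$ whose
coordinates sum to zero. Thus we have two instances of Notation~\ref{Nsheaf}, with
operators $\hat\partial$ and $\partial$, the second being a restriction of the
first. Notice that $e=\dim E\le L$.

For $y\in X^{\pm1}$, let $A_y$ be the set of vertices of $\Delta$ from which the
letter $y$ can be read. Since $q$ is cyclically reduced, each vertex lies in exactly
two of the sets $A_y$, and $\iota_x$ and $\tau_x$ map $\hat E_x$ isomorphically onto
the spans of $A_x$ and $A_{x^{-1}}$, respectively.\hfill\qed
\end{Not}

\begin{Lem}\label{Lhall}
If $V$ is a nonzero graded subspace of $E$, then $\dim W_V\ge\dim V+1$.
\end{Lem}

\begin{proof}
Put $U=W_V$. Then $U\ne0$, and the coordinates of each element of $U$ sum to zero.
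Let $\pi_y$ be the coordinate projection of $W$ onto the span of $A_y$, and let
$U_y=U\cap\im\pi_y$.

Choose a total order on the vertices. For a subspace $U'$ of $W$, let $\lead U'$ be
the set of vertices which occur as the greatest element of the support of some
nonzero element of $U'$. Then $\abs{\lead U'}=\dim U'$, and
$\lead U_y\subseteq A_y\cap\lead U$. Since $\iota_xV_x\subseteq U_x$ and
$\tau_xV_x\subseteq U_{x^{-1}}$,
$$2\dim V\le\sum_y\dim U_y\le\sum_y\abs{A_y\cap\lead U}=2\dim U.$$

Suppose that $\dim V=\dim U$. Then $\iota_xV_x=U_x$ and $\tau_xV_x=U_{x^{-1}}$ for
all $x$. Moreover, $\dim U_y=\abs{A_y\cap\lead U}$ for all $y$ and for every choice
of the order. If the order puts $A_y$ above all the other vertices, then
$\abs{A_y\cap\lead U}=\dim\pi_yU$. Hence $\pi_yU=U_y$. It follows that $U$ is
invariant under the operators
$$T_x=\tau_x\iota_x^{-1}\pi_x\quad\text{and}\quad
T_{x^{-1}}=\iota_x\tau_x^{-1}\pi_{x^{-1}}.$$
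Here $T_y$ sends a vertex to the vertex reached by reading $y$, or to $0$ if $y$
cannot be read.

Let $u$ be a vertex, and let $q_u$ be the cyclic permutation of $q$ which is read by
going once round $\Delta$ from $u$. This word cannot be read from any other vertex
in the same direction, because $q$ is not a proper power. It cannot be read in the
opposite direction, because no nontrivial element of a free group is conjugate to
its inverse. The composite of the $T_y$ along $q_u$ is therefore the coordinate
projection onto $\mathbb Cu$. Thus $U$ is invariant under all these projections, and
so contains a vertex. This is impossible, since the coordinates of a vertex sum
to~$1$.
\end{proof}

\begin{Thm}\label{Tshort}
Let $X$ be a generating family of a group $G$. Suppose that $q^m$ is a relator of
least length, where $m\ge1$ and $q$ is not a proper power. Then
$\delta(G,X)\ge\omega(m)$, that is,
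$$\bb(G)-\tfrac1{\abs G}\le\abs X-1-\omega(m).$$
\end{Thm}

\begin{proof}
By minimality, $q$ is cyclically reduced and has order exactly $m$ in $G$. We use
Notation~\ref{Ncircle}; the girth is $\gamma=mL$.

Form the graph $\hat\Delta$ which has a vertex $(g,u)$ for each $g\in G$ and each
vertex $u$ of $\Delta$, and has an edge from $(g,u)$ to $(gx,u')$ for each $g\in G$
and each edge of $\Delta$ from $u$ to $u'$ with label $x$. It is a covering of
$\Delta$, and its components are circles of length $mL$. The kernel of
$\hat\partial$ is the space of square-summable circulations on $\hat\Delta$, and
these circles form an orthogonal basis of it. By~\eqref{Edim},
$\dim_G\ker\hat\partial=L\cdot\frac1{mL}=\frac1m$.

Summing the coordinates in each $\hat E_x$ gives a bounded $G$-map
$\ker\hat\partial\to l^2(G\times X)$. It sends each circle to a closed path, so its
image lies in $\mathcal Z(G,X)$. Its kernel is $\ker\partial$. Hence
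$\delta(G,X)\ge\frac1m-\theta$, where $\theta=\dim_G\ker\partial$.

By Lemma~\ref{Lhall} and Theorem~\ref{Tkernel},
$\theta(\theta+1)\le(e/\gamma)^2\le\frac1{m^2}$. Therefore
$\theta\le\sqrt{\frac14+\frac1{m^2}}-\frac12$, and $\delta(G,X)\ge\omega(m)$. The
second formulation follows from~\eqref{Ebetti}.
\end{proof}

Since $\omega$ is decreasing, we have the following.

\begin{Cor}\label{Cgap}
Let $X$ be a generating family of a group $G$ in which every element of finite order
has order at most $m$. If $\delta(G,X)<\omega(m)$, then $G$ is free on $X$.

In particular, if $G$ is torsion-free and $\bb(G)>\abs X-2+\frac{\sqrt5-1}2$, then
$G$ is free on $X$.\hfill\qed
\end{Cor}

\begin{Rem}
In Theorem~\ref{Tshort}, the constant $\omega(1)=0.381\ldots$ cannot be replaced by
anything greater than $\frac12$. For $N\ge2$, the group
$G=\gen{x,y\mid x^Ny^N,\,x^{2N}}$ is an amalgam of two cyclic groups of order $2N$
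over a group of order~$2$. Here $x^Ny^N$ is a shortest relator,
$\bb(G)=\frac12-\frac1N$, and $\delta(G,\{x,y\})=\frac12+\frac1N$.\hfill\qed
\end{Rem}

\section{Random subgroups}\label{Srandom}

To apply Corollary~\ref{Cgap}, we need subgroups for which $\delta$ is small. We
shall find them under the following assumptions.

\begin{Hyps}\label{Hicc}
The group $G$ has a generating family $S$, $\bb(G)>0$, and the centralizer of each
nontrivial element of $G$ has infinite index.

In any group, the elements with finite conjugacy class form an amenable normal
subgroup $N$. If $\bb(G)>0$, then $N$ is finite, by
Remarks~\ref{Rfacts}\eqref{Iamen}. Hence the condition on centralizers is automatic
if $G$ is torsion-free, and in general it holds for $G/N$.\hfill\qed
\end{Hyps}

\begin{Not}\label{Nwalk}
Let $a_1,a_2,\ldots$ be independent letters, uniformly distributed in $S^{\pm1}$,
and let $p_i=a_1\cdots a_i\in G$. Fix $d\ge1$. For $n\ge1$, put
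$$g_j=p_{(j-1)n}^{-1}p_{jn}\quad(1\le j\le d),\qquad X_n=(g_1,\ldots,g_d),\qquad
H_n=\gen{g_1,\ldots,g_d}.$$
Thus $X_n$ consists of $d$ independent random words of length $n$, and
$p_n,p_{2n},\ldots,p_{dn}$ lie in $H_n$.

The average of the left translations by the elements of $S^{\pm1}$ and the average
of the right translations have the same norm $\rho$ on $l^2(G)$. Under
Hypotheses~\ref{Hicc}, $G$ is not amenable, and $\rho<1$ by Kesten's
theorem~\cite{Kesten59}.

Let $\mathcal I$ denote the set of subgroups of infinite index in $G$.\hfill\qed
\end{Not}

\begin{Thm}\label{Trandom}
Suppose that Hypotheses~$\ref{Hicc}$ hold, and let $\epsilon>0$. With probability
tending to $1$ as $n\to\infty$, either $H_n$ has finite index in $G$ or
$\delta(H_n,X_n)<\epsilon$.
\end{Thm}

We shall show that the $H_n$-translates of the $d$ random paths have nearly
orthogonal projections to $\mathcal H(G,S)$. Spectral properties of random words are
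used for a different purpose, the study of random quotients, in~\cite{DS26}. Because
$H_n$ depends on the walk, our estimates have to be uniform over $\mathcal I$.
Hypotheses~\ref{Hicc} are in force in the next three lemmas.

\begin{Lem}\label{Lcoset}
The numbers $\eta_t:=\sup\{\Prob(p_t\in Kh):K\in\mathcal I,\ h\in G\}$ tend to $0$
as $t\to\infty$.
\end{Lem}

\begin{proof}
For $K\in\mathcal I$, let $M_K$ be the Markov operator of the walk on
$l^2(K\backslash G)$; it is a self-adjoint contraction. The absolute value of an
eigenvector with eigenvalue $\pm1$ would be constant, so there are no such
eigenvectors. Writing $1_K$ for the basis vector at the coset $K$, we see from the
spectral theorem that $\norm{M_K^t1_K}^2=\Prob(p_{2t}\in K)$ decreases to $0$.

This quantity is a continuous function of $K\in\{0,1\}^G$. The set $\mathcal I$ is
closed in $\{0,1\}^G$, because subgroups of finite index are finitely generated. By
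Dini's theorem, the convergence is uniform on $\mathcal I$. Finally,
$\Prob(p_t\in Kh)\le\norm{M_K^t1_K}$.
\end{proof}

\begin{Lem}\label{Lvisits}
Let $v_N$ be the maximum, over $K\in\mathcal I$ and $h\in G$, of the number of $i$
such that $0\le i<N$ and $p_i\in Kh$. Then $v_N/N\to0$ almost surely.
\end{Lem}

\begin{proof}
Fix $l\ge1$, and divide the indices $0,1,2,\ldots$ into consecutive blocks of
length~$l$. For a block $B$ and $K\in\mathcal I$, let $V_K(B)$ be the number of
pairs $i<j$ in $B$ with $p_i^{-1}p_j\in K$. For fixed $K$, these variables are
independent and identically distributed, with mean at most $l^2\alpha_l$, where
$\alpha_l=\frac1l\sum_{t=1}^l\eta_t$. They depend on $K$ only through its
intersection with the ball of radius $l$, for which there are finitely many
possibilities. The strong law of large numbers therefore holds uniformly in~$K$.

If the walk visits $Kh$ exactly $u$ times during $B$, then
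$\binom u2\le V_{h^{-1}Kh}(B)$, whence $u\le1+\sqrt{2V_{h^{-1}Kh}(B)}$. Averaging
over the blocks and using concavity of the square root, we get
$\limsup v_N/N\le\frac1l+\sqrt{2\alpha_l}$ almost surely. By Lemma~\ref{Lcoset}, the
right-hand side tends to $0$ as $l\to\infty$.
\end{proof}

\begin{Lem}\label{Lcross}
For a non-negative $f\in l^2(G)$ and $k\in G$, put
$f_N(k)=\sum_{0\le i,j<N}f(p_i^{-1}kp_j)$. Then
$$\frac1{N^2}\sup_{K\in\mathcal I}\ \sum_{k\in K-\{1\}}f_N(k)^2\longrightarrow0
\quad\text{in probability.}$$
\end{Lem}

\begin{proof}
For a quadruple $Q=(i,j,i',j')$ of indices, let
$$c_Q:=\sum_{k\in G}f(p_i^{-1}kp_j)f(p_{i'}^{-1}kp_{j'})
=\sum_{h\in G}f(h)f(p_{i'}^{-1}p_i\,h\,p_j^{-1}p_{j'}).$$
Arrange the four indices as $t_1\le t_2\le t_3\le t_4$, and put
$D(Q)=(t_2-t_1)+(t_4-t_3)$. This is the number of $t$ such that $a_t$ occurs in
exactly one of the words $p_{i'}^{-1}p_i$ and $p_j^{-1}p_{j'}$, once their common
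initial letters have been cancelled. Now $c_Q$ is the matrix coefficient at $f$ of a
product of left and right translations by single letters. Averaging over the $D(Q)$
letters which occur once, with the others fixed, replaces each of the corresponding
factors by an operator of norm $\rho$. Thus $\Ex c_Q\le\rho^{D(Q)}\norm f^2$. Also
$\sum_Q\rho^{D(Q)/2}\le CN^2$, where $C=24(1-\sqrt\rho)^{-2}$. Hence, for each
$T\ge0$,
\begin{equation}\label{Efar}
\Ex\sum_{D(Q)\ge T}c_Q\le C\rho^{T/2}N^2\norm f^2.
\end{equation}

The case $T=0$ says that $\Ex\norm{f_N}^2\le CN^2\norm f^2$. Since $f$ is bounded
above by a multiple of the characteristic function of a finite set plus a
non-negative function of arbitrarily small norm, we may assume that $f$ is the
characteristic function of a finite set $B$. Then $\sum_{k\in K-\{1\}}f_N(k)^2$
counts the pairs $(Q,k)$ such that
$$k\in K-\{1\},\qquad p_i^{-1}kp_j\in B,\qquad p_{i'}^{-1}kp_{j'}\in B.$$
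Fix $T$. The number of pairs with $D(Q)\ge T$ is bounded, for all $K$ at once, by
the sum in~\eqref{Efar}. If $D(Q)<T$, then the four indices split into two couples,
each differing by less than $T$, and there are two cases.

Suppose first that $(i',j')$ is within $T$ of $(i,j)$, or of $(j,i)$, in each
coordinate. Once $i$ and $h=p_i^{-1}kp_j\in B$ are chosen, we have $p_j\in Kp_ih$,
which leaves at most $v_N$ choices for $j$; these choices determine $k$. So there are
at most $2(2T)^2\abs BNv_N$ such pairs, and this is $o(N^2)$ almost surely, by
Lemma~\ref{Lvisits}.

Suppose next that $\abs{i-j}<T$ and $\abs{i'-j'}<T$. Then $h=p_i^{-1}kp_i$ and
$h'=p_{i'}^{-1}kp_{i'}$ lie in a finite subset $B'$ of $G-\{1\}$ which depends only
on $B$ and $T$. Given $h$ and $h'$, the element $p_i^{-1}p_{i'}$ must lie in a
specified right coset of the centralizer of $h$, and this centralizer belongs to
$\mathcal I$. Even if we let $k$ range over $G-\{1\}$, the expected number of such
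pairs is at most $(2T)^2\abs{B'}^2\sum_{i,i'}\eta_{\abs{i-i'}}$. This is $o(N^2)$,
by Lemma~\ref{Lcoset}.

The result follows on letting $N\to\infty$ and then $T\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{Trandom}$]
Put $N=dn$ and $H=H_n$. Let $P$ be the orthogonal projection of $l^2(G\times S)$
onto $\mathcal H(G,S)$. For $g\in G$ and $y\in S^{\pm1}$, let
$[g,y]\in l^2(G\times S)$ be the path of length one which starts at $g$ and reads
$y$. Since the elements of $\mathcal H(G,S)$ are circulations,
\begin{equation}\label{Eharm}
\sum_{y\in S^{\pm1}}P[g,y]=0\quad\text{for all }g\in G.
\end{equation}
Let $c_i=[p_{i-1},a_i]$. For $1\le j\le d$, let $z_j$ be the sum of the $c_i$ with
$(j-1)n<i\le jn$; it is a path from $p_{(j-1)n}$ to $p_{jn}$.

There is a bounded $H$-map $T\colon l^2(H\times X_n)\to\mathcal H(G,S)$ which, for
each $k\in H$, sends the edge $(kp_{(j-1)n},g_j)$ to $kPz_j$. It sends a closed path
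to the projection of a closed path, which is zero. Hence
$\mathcal Z(H,X_n)\subseteq\ker T^*T$. Put $M_{jl}(k)=\gen{Pz_j,kz_l}$. When
$T\ne0$, inequality~\eqref{Emoment} gives
\begin{equation}\label{Eratio}
\delta(H,X_n)\le d-\frac{\bigl(\sum_jM_{jj}(1)\bigr)^2}
{\sum_{j,l}\sum_{k\in H}\abs{M_{jl}(k)}^2}.
\end{equation}

Define $f(h)=\max_{y,y'}\abs{\gen{P[1,y],[h,y']}}$. Then $f\in l^2(G)$, and
$\sum_{j,l}\abs{M_{jl}(k)}\le f_N(k)$. By Lemma~\ref{Lcross}, on the event that $H$
has infinite index, the terms with $k\ne1$ contribute $o(n^2)$, in probability, to
the denominator in~\eqref{Eratio}.

It remains to evaluate $M_{jl}(1)$, which is a sum of terms
$Y_{ii'}:=\gen{Pc_i,c_{i'}}$. The diagonal term $Y_{ii}$ depends only on $a_i$, and
has mean $\sigma:=\bb(G)/\abs S>0$. For $i<i'$, the term $Y_{ii'}$ depends only on
$a_i,\ldots,a_{i'}$. By~\eqref{Eharm}, its average over $a_{i'}$, with the other
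letters fixed, is zero. The same holds for its average over $a_i$, since
$p_i^{-1}c_i=-[1,a_i^{-1}]$, while $p_i^{-1}c_{i'}$ does not involve $a_i$.
Consequently the random variables $Y_{ii'}$, $i<i'$, are pairwise orthogonal.
Moreover,
$$\Ex\abs{Y_{ii'}}^2\le\Ex f(p_{i'-i})^2\le\rho^{i'-i}\norm f^2.$$
So the sum of the off-diagonal terms in $M_{jl}(1)$ has second moment $O(n)$. By the
law of large numbers, $M_{jl}(1)/n$ converges in probability to $\sigma$ if $j=l$,
and to $0$ otherwise.

Thus, on the event that $H$ has infinite index, the right-hand side
of~\eqref{Eratio} tends in probability to $d-(d\sigma)^2/(d\sigma^2)=0$.
\end{proof}

Combining Theorem~\ref{Trandom} with Corollary~\ref{Cgap}, we get the following.

\begin{Cor}\label{Crandom}
Let $G$ be a finitely generated torsion-free group with $\bb(G)>0$. With probability
tending to $1$ as $n\to\infty$, the subgroup generated by $d$ independent random
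words of length $n$ is either free on these words or of finite index in $G$.
\hfill\qed
\end{Cor}

\section{Groups without free subgroups}\label{Sfree}

We can now prove the theorem stated in Section~\ref{Ssummary}.

\begin{Thm}\label{Tfree}
Let $G$ be a group which does not contain $F_2$, and in which every element of
finite order has order at most $m$.
\begin{enumerate}[\normalfont(i)]
\item\label{Ibound} $\bb(G)\le1-\omega(m)<1$.
\item\label{Isimple} If $\bb(G)>0$, then $G$ has a subgroup of finite index all of
whose proper normal subgroups are finite.
\end{enumerate}
\end{Thm}

\begin{proof}
\eqref{Ibound}. The hypotheses pass to subgroups. By
Remarks~\ref{Rfacts}\eqref{Iunion}, we may assume that $G$ is finitely generated,
and we may also assume that $\bb(G)>0$. Factoring out a finite normal subgroup
preserves the hypotheses and, by Remarks~\ref{Rfacts}\eqref{Ifinite}, does not
decrease $\bb$. We may therefore assume that Hypotheses~\ref{Hicc} hold.

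Take $d=2$ in Notation~\ref{Nwalk}. The subgroup $H_n$ is never free on $X_n$, so
$\delta(H_n,X_n)\ge\omega(m)$ always, by Corollary~\ref{Cgap}. By
Theorem~\ref{Trandom}, some $H_n$ has finite index in $G$. This $H_n$ is infinite,
and Remarks~\ref{Rfacts}\eqref{Iindex} and~\eqref{Ebetti} give
$$\bb(G)\le\bb(H_n)=1-\delta(H_n,X_n)\le1-\omega(m).$$

\eqref{Isimple}. By~\eqref{Ibound}, every subgroup of $G$ has $\bb<1$. By
Remarks~\ref{Rfacts}\eqref{Iindex}, every subgroup of finite index has index less
than $1/\bb(G)$. Let $G_0$ be one whose index is as large as possible. Then
$\bb(G_0)>0$, and each proper normal subgroup $N$ of $G_0$ has infinite index. Since
$\bb(N)<\infty$, Remarks~\ref{Rfacts}\eqref{Inormal} shows that $N$ is finite.
\end{proof}

The case $m=1$ is the following, since $1-\omega(1)=\frac{\sqrt5-1}2$.

\begin{Cor}\label{Cmain}
Let $G$ be a torsion-free group with $\bb(G)>0$. If $\bb(G)>\frac{\sqrt5-1}2$, or if
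$G$ has no simple subgroup of finite index, then $G$ contains $F_2$.\hfill\qed
\end{Cor}

Letting $m$ vary, we see that the unbounded torsion in Osin's examples cannot be
avoided.

\begin{Cor}
A group with $\bb\ge1$ either contains $F_2$ or has elements of arbitrarily large
finite order.\hfill\qed
\end{Cor}

\begin{Rem}
Here is what is left of the problem of Peterson and Thom. Suppose that some
torsion-free group with $\bb>0$ does not contain $F_2$. By
Remarks~\ref{Rfacts}\eqref{Iunion} and Corollaries~\ref{Cmain} and~\ref{Crandom}, it
has a finitely generated simple subgroup $G$ with
$0<\bb(G)\le\frac{\sqrt5-1}2$ such that two long random words generate $G$ with
probability tending to~$1$. We have not been able to rule out such a group.\hfill\qed
\end{Rem}

\section{Left-orderable groups}\label{Sorder}

Bieri asked whether every group of homological dimension at most one is locally
free. This was proved in~\cite{KLL09} for groups satisfying the Atiyah conjecture.
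The proof below is theirs, modified so that it needs only $(\star)$.

\begin{Thm}
If $G$ is left orderable, or, more generally, satisfies $(\star)$, and $G$ has
homological dimension at most one, then $G$ is locally free.
\end{Thm}

\begin{proof}
We may assume that $G$ is generated by $d<\infty$ elements. Let $\mathcal U$ be the
ring of operators affiliated to the von Neumann algebra of $G$, with its additive
and cofinal dimension function~\cite[Chapter~8]{Lueck02}. By $(\star)$, the nonzero
elements of $\mathbb ZG$ are units of $\mathcal U$.

A countable group of homological dimension at most one has cohomological dimension
at most two~\cite[Theorem~4.6(b)]{Bieri81}. So there is an exact sequence
$$0\longrightarrow P\longrightar\!\!\!\!\phantom{}\mathbb ZG^d\longrightarrow\mathbb ZG\longrightarrow
\mathbb Z\longrightarrow0$$
in which $P$ is a direct summand of a free module $\bigoplus_R\mathbb ZG$. Since
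$\mathrm H_2(G;\mathcal U)=0$, the module $\mathcal U\otimes_{\mathbb ZG}P$ embeds
in $\mathcal U^d$, and has finite dimension. Hence $P$ has a finitely generated
submodule $P_0$ such that $\mathcal U\otimes_{\mathbb ZG}(P/P_0)$ has dimension less
than $1$.

All but finitely many of the coordinate maps $P\to\mathbb ZG$ vanish on $P_0$. The
image of such a map generates a left ideal of $\mathcal U$ of dimension less than
$1$, and is therefore zero. Thus $P$ is a summand of a finitely generated free
module. The augmentation ideal is now finitely presented and flat, hence projective,
and $G$ is free by Stallings' theorem~\cite{Stallings68}.
\end{proof}

\end{document}
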